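\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SO}{SO}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Cbar}{\overline C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
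\newcommand{\Cp}{\mathbb C_p}
\newcommand{\OC}{\mathcal O\mathbb C_{\log}}
\newcommand{\Ohat}{\widehat{\mathcal O}}
\newcommand{\an}{\mathrm{an}}

\title{Zilber--Pink for Galois images in degenerating families over curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a finiteness theorem of Zilber--Pink type for smooth projective
families over a curve, with no restriction on the Hodge numbers. Suppose
that the monodromy is simple and that the family degenerates at a point
whose decomposition group has dimension \(a\). Then only finitely many
algebraic fibers, of all degrees together, are special in codimension at
least \(a+2\) for the \(p\)-adic Galois action. In particular, a
symplectic family of rank at least ten with maximally unipotent monodromy
has only finitely many fibers with exceptional algebraic cycles. The proof
compares two bounds for the height of a special point in terms of its
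degree. The upper bound comes from Runge's method, and the lower bound from
a capacity estimate for Sen operators. Neither isogeny estimates nor point
counting are used.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let \(C\) be a smooth geometrically connected curve over a number field
\(K\), with completion \(\Cbar\), and let \(f:\mathcal X\to C\) be smooth
and projective. The Zilber--Pink conjecture for variations of Hodge
structure \cite{Kli17,BKU24} asserts that the period map meets the
Mumford--Tate subdomains of codimension at least two at finitely many
points of \(C\). We study the counterpart of this statement for Galois
representations, which controls the special points that come from
algebraic cycles.

Fix a prime \(p\) and a direct summand \(\mathbb V\) of some
\(R^if_*\mathbb Q_p\). Let \(\fg\) be the Lie algebra of its geometric
monodromy group, which is semisimple \cite{Del71}. For \(s\in C(\Qbar)\),
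the group \(\Gal(\Qbar/K(s))\) acts on \(\fg\). The Lie algebra of its
image is a subalgebra \(\fh_s\) of \(\operatorname{Der}(\fg)=\fg\). We call
\((s,\fh)\) a \emph{special pair} if \(\fh\) is a Lie subalgebra with
\(\fh_s\subseteq\fh\subsetneq\fg\). An open subgroup of the Galois group
then acts on \(\fg/\fh\), and we set
\[
 D:=\dim\fg/\fh,\qquad
 \kappa:=\min_{w\mid p}\ \#\{\text{nonzero Hodge--Tate weights of }
 \fg/\fh\text{ at }w\},
\]
where weights are counted with multiplicity. If \(\fh\) is the stabilizer
of some algebraic classes, then \(\kappa/2\) is the codimension of the
subdomain on which these classes remain Hodge.

A \emph{cusp} is a point \(c\in\Cbar\setminus C\) with infinite local
monodromy. We write \(a\) for the dimension of the image in \(\Aut(\fg)\)
of the decomposition group of \(c\) in the arithmetic fundamental group of
\(C\). Thus \(a\) measures the local monodromy together with the Galois
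action on the limit fiber. Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose that \(\fg\) is simple and that \(c\) is a cusp. Then only finitely
many points \(s\in C(\Qbar)\) belong to a special pair with
\(\kappa/2\ge a+2\). More generally, only finitely many belong to a special
pair with
\begin{equation}\label{eq:criterion}
 D>a\qquad\text{and}\qquad (D-a)(\kappa-2)>(a+1)D .
\end{equation}
\end{theorem}

For a large class of families, \eqref{eq:criterion} holds for every
reductive \(\fh\).

\begin{corollary}\label{cor:mum}
Suppose that \(\mathbb V\) is cut out by a relative algebraic
correspondence, that its connected monodromy group is \(\Sp_{2r}\) or
\(\SO_{2r+1}\) in the standard representation, and that the local monodromy
at some cusp is a single Jordan block.
\begin{enumerate}
\item If \(r\ge3\), then \(\fh_s\) has codimension less than \(4r\) in
 \(\fg\) for all but finitely many \(s\in C(\Qbar)\).
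\item Suppose that the group is \(\Sp_{2r}\) with \(r\ge5\). Then for all
 but finitely many \(s\in C(\Qbar)\), no proper reductive algebraic
 subalgebra of \(\fg\) contains \(\fh_s\). For these \(s\), every
 algebraic class in a tensor power of \(\mathbb V_s\) is
 \(\Sp_{2r}\)-invariant, and the Galois image is open in
 \(\GSp_{2r}(\mathbb Q_p)\) as soon as \(\mathbb V_s\) is semisimple.
\end{enumerate}
\end{corollary}

Part (2) is the whole Zilber--Pink conjecture for these families, with
algebraic classes in place of Hodge classes. In particular, the Hodge
conjecture implies that their Hodge locus is finite. The invariant part of
the Dwork family of odd degree at least \(11\) is an example \cite{HST10}.

Theorem~\ref{thm:main} does not require \(\fh\) to be defined by Hodge
classes. It therefore also applies to potential counterexamples to the
Mumford--Tate conjecture, about which the Zilber--Pink conjecture for
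\(\mathcal A_g\) says nothing.

\begin{corollary}\label{cor:mt}
Let \(A\to C\) be an abelian scheme of relative dimension \(g\ne4\), with
monodromy group \(\Sp_{2g}\) and with totally multiplicative reduction at
some point of \(\Cbar\). Among the points \(s\in C(\Qbar)\) with
\(\End_{\Qbar}(A_s)=\mathbb Z\), all but finitely many have open Galois
image in \(\GSp_{2g}(\mathbb Q_p)\).
\end{corollary}

Pink \cite[Theorem~5.14]{Pin98} proved that the image is open for every
abelian variety with endomorphism ring \(\mathbb Z\), unless \(2g\) is a
\(k\)-th power or equals \(\binom{2k}{k}\) for an odd \(k>1\). The
corollary is new in the excluded dimensions \(g=10,16,32,\ldots\).

Earlier finiteness theorems for unlikely points on curves follow the
strategy of Habegger and Pila \cite{HP12}. Daw and Orr \cite{DO25,DO23}
carried it out under multiplicative degeneration, using Andr\'e's
\(G\)-function method \cite{And89}. The degeneration hypothesis was removed
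for \(\mathcal A_2\) in \cite{OAI26a}, and for \(Y(1)^3\) by Papas
\cite{Pap26}, whose paper was the starting point of this one. A proof of
the conjecture for all mixed Shimura varieties has since been announced
\cite{OAI26b}. We have not seen it and do not use it.

That strategy has three steps. One bounds the height of a special point by
a power of its degree. One then bounds its complexity by the isogeny
estimates of Masser and W\"ustholz. Finally one applies the counting
theorem of Pila and Wilkie. The first step is available for many
degenerating families of higher weight \cite{And89,Pap22,Urb25}, but the
second is a theorem about abelian varieties. For general families, Cadoret
and Tamagawa \cite{CT13} proved that the points with \(\fh_s\ne\fg\) of
\emph{bounded degree} are finite in number, and Baldi, Binyamini and
Urbanik \cite{BBU26} proved that Hodge generic algebraic points are dense.

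We dispense with the complexity of the point altogether. We show instead
that an unlikely point has \emph{large} height, and we make the exponent in
the upper bound small enough to contradict this.

\subsection{Two height bounds}\label{subsec:bounds}
Let \(h(s)\ge1\) be a Weil height on \(\Cbar\) for an ample divisor, and
let \(d(s):=[K(s):K]\). The lower bound needs no hypothesis on the family
or on the curve.

\begin{theorem}\label{thm:lower}
For every special pair with \(\kappa\ge3\),
\[
 h(s)\gg d(s)^{(\kappa-2)/D}.
\]
\end{theorem}

\begin{theorem}\label{thm:upper}
Suppose that \(\fg\) is simple and that \(c\) is a cusp. For every special
pair with \(D>a\),
\[
 h(s)\ll d(s)^{(a+1)/(D-a)}\log\bigl(2d(s)\bigr).
\]
\end{theorem}

The first exponent vanishes in codimension one, as it must for the CM
points of the modular curve. Condition \eqref{eq:criterion} says that it
exceeds the second.

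We do not reach the conjectured range \(\kappa/2\ge2\), and
Theorem~\ref{thm:main} covers neither compact curves nor one-parameter
families of Calabi--Yau threefolds. In those cases Theorem~\ref{thm:lower}
reduces the problem to an upper bound \(h(s)\ll_\epsilon d(s)^\epsilon\).

\subsection{Outline of the proof}\label{subsec:outline}

\subsubsection{Congruence covers}
For every power \(m\) of \(p\), a special point \(s\) lifts without field
extension to a point \(P\) on a cover \(X\) of degree \(m^D\). These are
the covers of \cite{CT13}, but we let \(m\) grow with \(d(s)\). The
arithmetic Hodge index theorem on \(X\) bounds the intersection of \(P\)
with any arithmetic divisor of degree zero (Section~\ref{sec:point}). We
use Green functions supported on discs, as in \cite{Bos99,BC22}, so that no
global invariant of \(X\) enters.

\subsubsection{Places near the cusp}
The point \(P\) comes close to at most half of the points above \(c\). This
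is the situation of Runge's method \cite{Bom83,BP11}, and it gives
Theorem~\ref{thm:upper} (Section~\ref{sec:upper}).

\subsubsection{Sen operators and capacity}
The arithmetic and geometric Sen operators \cite{Pan22,RC22,He22} span a
plane that varies equivariantly along the tower
(Section~\ref{sec:sen}). As for the Hodge--Tate period map \cite{Sch15},
its coordinates can be approximated at finite level. At the \(p\)-adic
conjugates of \(P\), the plane satisfies \(\kappa-1\) conditions. Averaging
over translates shows that these conjugates lie in a set of normalized
capacity \(O(m^{2-\kappa})\) (Section~\ref{sec:capacity}). The slicing used
there is modeled on Vitushkin's bounds for covering numbers \cite{YC04}.
Conjugates that are concentrated in a small set force a large height, a
principle familiar from \cite{BZ01}.

\subsection{Notation}\label{subsec:notation}
We write \(d=d(s)\) and \(h=h(s)\). Implied constants, and quantities
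called \emph{bounded}, depend only on \(C\), \(\mathbb V\) and the choices
of \S\ref{subsec:tower}. They do not depend on \(s\), \(\fh\) or \(m\).

For a place \(v\) of \(K\), let \(\mathbb C_v\) be a completed algebraic
closure of \(K_v\), with the absolute value extending the usual one on
\(\mathbb Q_v\). Sums over \(v\) carry the weights
\([K_v:\mathbb Q_v]/[K:\mathbb Q]\). For a curve \(Y\) over \(K\), we write
\(Y_v^{\an}\) for the Riemann surface or Berkovich curve attached to
\(Y_{\mathbb C_v}\).

\section{Preliminaries}\label{sec:prelim}

\subsection{The tower}\label{subsec:tower}
Let \(G:=\Aut(\fg)^\circ\) and \(N:=\dim\fg\). Let
\(\mathbb W\subseteq\End\mathbb V\) be the local system with fiber \(\fg\).
Its geometric monodromy is a compact group whose Zariski closure has
identity component \(G\). Since \(G\) is semisimple, it contains an open
subgroup of \(G(\mathbb Q_p)\). Fix a lattice \(\Lambda_0\subset\fg\) and a
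large integer \(j_0\ge2\), and set
\[
 \Lambda:=\fg\cap p^{j_0}\End(\Lambda_0),\qquad
 \Gamma:=\exp\Lambda,\qquad \Gamma_m:=\exp(m\Lambda),
\]
where \(m\) denotes a power of \(p\).

The groups \(\Gamma_m\) are normal in the uniform group \(\Gamma\), and
\(\exp(y)\Gamma_m=\exp(y+m\Lambda)\). For a subalgebra
\(\mathfrak d\subseteq\fg\), the set \(\exp(\Lambda\cap\mathfrak d)\) is a
subgroup. It contains every closed subgroup of \(\Gamma\) whose Lie algebra
lies in \(\mathfrak d\), and its image in \(\Gamma/\Gamma_m\) has order
\(m^{\dim\mathfrak d}\). See \cite[Chapters~4 and~9]{DDMS99}.

We compose \(g\mapsto g-1\) with a linear retraction
\(p^{j_0}\End(\Lambda_0)\to\Lambda\cong\mathbb Z_p^N\). This gives a
morphism of varieties
\[
 t=(t_1,\ldots,t_N):G\longrightarrow\mathbb A^N
\]
that induces a bijection \(\Gamma/\Gamma_m\to(\mathbb Z/m)^N\) for every
\(m\).

Our theorems are unaffected by a finite extension of \(K\) or a finite
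\'etale cover of \(C\). We may therefore assume that the geometric and the
arithmetic monodromy of \(\mathbb W\) are both equal to \(\Gamma\). The
local monodromies are then unipotent, being quasi-unipotent and congruent
to \(1\) modulo \(p^2\). We obtain geometrically connected smooth
projective curves \(C_m\) over \(K\), Galois over \(\Cbar\) with group
\(\Gamma/\Gamma_m\).

We also fix a finite morphism \(x:\Cbar\to\mathbb P^1\). If a cusp \(c\) is
given, we take it to be \(K\)-rational and a simple zero of \(x\). Let
\(B\subset\mathbb A^1(\Qbar)\) consist of the finite critical values of
\(x\) and its finite values on \(\Cbar\setminus C\). We discard the
finitely many \(s\) with \(x(s)\in B\cup\{\infty\}\).

Let \((s,\fh)\) be a special pair, where the fiber \(\mathbb W_s\) is
identified with \(\fg\) through a point
\(\tilde s\in\varprojlim C_m(\Qbar)\) above \(s\). Set
\(H:=\exp(\Lambda\cap\fh)\). The orbit of \(\tilde s\) under
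\(\Gal(\Qbar/K(s))\) lies in \(H\tilde s\). Consider the cover
\[
 \pi:X:=H\backslash C_m\longrightarrow\Cbar,\qquad n:=\deg\pi=m^D .
\]
The image of \(\tilde s\) in \(X\) is a closed point \(P\) of degree \(d\).

\subsection{Covers of discs}\label{subsec:discs}

\begin{lemma}\label{lem:split}
Consider the pullback of a finite morphism of algebraic curves to an open
disc of radius \(\delta\) over \(\mathbb C_v\). Suppose that it is \'etale,
of degree \(k\).
\begin{enumerate}
\item If \(v\) is archimedean, or if the degree of the Galois closure is
 prime to the residue characteristic, the cover is trivial.
\item If \(v\) has residue characteristic \(\ell\), the cover is trivial
 over the concentric disc of radius \(\delta/(\ell^2k)\).
\end{enumerate}
\end{lemma}

For (1) see \cite[\S6.3]{Ber93}. Part (2) follows from the theorem of Dwork
and Robba \cite{DR79}.

\subsection{Piecewise linear functions}\label{subsec:pl}
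Let \(Y\) be a smooth projective curve over \(\Cp\). A \emph{piecewise
linear function} on \(Y^{\an}\) is a real linear combination of model
functions. It is affine on the edges of a finite metric graph and locally
constant elsewhere \cite{Thu05}. Its Laplacian \(dd^c\phi\) is a finitely
supported measure of total mass zero, and its \emph{energy} is
\[
 \int|\nabla\phi|^2=-\int\phi\,dd^c\phi .
\]
Pullback along a finite morphism multiplies the energy, and the total
variation of the Laplacian, by the degree. For \(Y\) finite over
\(\Cbar_{\Cp}\), we write \(\mathcal E(\phi)\) and \(\|\phi\|\) for these
two quantities divided by the degree of \(Y\) over \(\Cbar\). They are thus
invariant under pullback. We have
\begin{equation}\label{eq:pl}
 \mathcal E(\phi)\le\|\phi\|\sup|\phi|,\qquad
 \|\min(\phi,1)\|\le\|\phi\| .
\end{equation}
The second inequality holds because truncation from above does not increase
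the positive part of the Laplacian. Since \(\mathcal E\) is a nonnegative
quadratic form, averaging over a finite group of automorphisms does not
increase it.

\subsection{Arithmetic divisors}\label{subsec:arakelov}
An \emph{arithmetic divisor} \(\overline F\) on \(X\) is a real divisor
\(F\) with Galois invariant Green functions \(g_{F,v}\) on the curves
\(X_v^{\an}\), defining an integrable adelic metric. We write
\(\omega_{F,v}\) for the curvature measures. If \(F\) and \(F'\) have
disjoint supports, then
\begin{equation}\label{eq:intersection}
 \overline F\cdot\overline F{}'
 =\sum_v\Bigl(g_{F,v}(F')+\int g_{F',v}\,\omega_{F,v}\Bigr).
\end{equation}
The arithmetic Hodge index theorem of Faltings and Hriljac, in the form
given in \cite{YZ17}, states that \(\overline F{}^2\le0\) if \(\deg F=0\).
Hence, for two arithmetic divisors of degree zero,
\begin{equation}\label{eq:hodge}
 (\overline F\cdot\overline F{}')^2
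 \le(-\overline F{}^2)\,(-\overline F{}'^{\,2}).
\end{equation}

Let \(\overline L\) be the polar divisor of \(x\) on \(X\), with the Green
functions \(\log^+|x|_v\). It is a pullback from \(\mathbb P^1\), and
\(\overline L{}^2=0\).

\section{The lifted point}\label{sec:point}

Let \(v\) be a place of \(K\), and let \(z\) be one of the \(d\) points of
\(P\) in \(X(\mathbb C_v)\). Set
\[
 \delta_z:=\min\Bigl(1,\ \min_{b\in B}|x(z)-b|_v\Bigr).
\]
The morphism \(x:X\to\mathbb P^1\) is \'etale over the open disc of radius
\(\delta_z\) around \(x(z)\). We apply Lemma~\ref{lem:split} first to
\(\Cbar\to\mathbb P^1\) and then to \(\pi\), whose Galois closure has
\(p\)-power degree. We obtain an open disc \(\Delta_z\subset X_v^{\an}\)
around \(z\), mapped isomorphically by \(x\) onto a disc of radius
\(r_z=\lambda_v\delta_z\). Here \(\lambda_v=\frac12\) at archimedean places
and \(\lambda_v=1\) at almost all places. For \(v\nmid p\) the number
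\(\lambda_v\le1\) does not depend on \(m\), while for \(v\mid p\) we have
\(0\le\log\lambda_v^{-1}\ll1+\log m\). At finite places all radii are taken
in \(|\mathbb C_v^\times|\).

Let \(g_z\) be equal to \(\log(r_z/|x-x(z)|_v)\) on \(\Delta_z\) and to
zero elsewhere. Its curvature \(\omega_z\) is a probability measure on the
boundary of \(\Delta_z\). The functions \(g_{P,v}:=\sum_zg_z\) define an
arithmetic divisor \(\overline P\). The divisor
\[
 \overline P_0:=\overline P-\frac{d}{\deg L}\,\overline L
\]
has degree zero.

\begin{proposition}\label{prop:point}
For every arithmetic divisor \(\overline F\) of degree zero on \(X\),
\[
 (\overline F\cdot\overline P_0)^2\ll
 d\,(h+\log m)\Bigl(1+\frac dn\Bigr)\,(-\overline F{}^2).
\]
\end{proposition}

\begin{proof}
We trivialize the normal bundle of \(P\) by \(\partial/\partial x\), which
is defined over the residue field of \(P\). This gives
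\[
 \overline P{}^2=\sum_v\sum_z\Bigl(\log r_z+
 \sum_{z'\ne z}\Bigl(g_{z'}(z)+\int g_z\,\omega_{z'}\Bigr)\Bigr).
\]
The terms with \(z'\ne z\) are nonnegative. The sum of the numbers
\(\log\delta_z^{-1}\) is at most \(d\) times the sum of the heights of
\(x(s)-b\) for \(b\in B\). Hence
\(\overline P{}^2\ge-O\bigl(d(h+\log m)\bigr)\).

The integral \(\int g_z\,\omega_{L,v}\) is bounded at archimedean places.
It vanishes at finite places, since an open disc of radius at most one does
not contain the Gauss point. By \eqref{eq:intersection} we get
\(\overline L\cdot\overline P\ll dh\). Since \(\overline L{}^2=0\) and
\(\deg L\ge n\), it follows that
\[
 -\overline P{}_0^2\ll d(h+\log m)+d^2h/n .
\]
We conclude by \eqref{eq:hodge}.
\end{proof}

\section{Places near the cusp}\label{sec:upper}

In this section \(\fg\) is simple and \(c\) is a cusp. We prove
Theorem~\ref{thm:upper}.

\subsection{Separating the points above the cusp}\label{subsec:separate}
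For each \(v\), let \(\Omega_v\subset\Cbar_v^{\an}\) be an open disc around
\(c\) that contains no other point of \(\Cbar\setminus C\) and is mapped
isomorphically by \(x\) onto \(|x|_v<\rho_v\). We take \(\rho_v\le1\), with
equality for almost all \(v\).

The ramification indices of \(\pi\) divide \(m\). After pullback along
\(x=u^m\) and normalization, the cover of \(\Omega_v\) therefore becomes
\'etale. By Lemma~\ref{lem:split}, it is trivial for \(v\nmid p\). For
\(v\mid p\), it is trivial once the radius in \(u\) is divided by \(p^2n\).
At these places we replace \(\rho_v\) by \(\rho_v(p^2n)^{-m}\). Then, at
every place, each connected component of \(\pi^{-1}(\Omega_v)\) contains
exactly one point above \(c\). If a point \(z\) of \(P\) lies in the
component of \(Q\), we say that \(P\) is \emph{\(v\)-adically close} to
\(Q\).

Let \(\overline c\) be the divisor \([c]\) with the Green functions equal
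to \(\log(\rho_v/|x|_v)\) on \(\Omega_v\) and to zero elsewhere. Before the
radii above \(p\) are changed, it defines a Weil height for the ample
divisor \([c]\). Hence, for \(m\ge p\) and a fixed \(c_1>0\),
\begin{equation}\label{eq:cusp}
 \frac1d\sum_vg_{c,v}(\pi_*P)\ge c_1h-O(m\log m),\qquad
 -\overline c{}^2=\sum_v\log\rho_v^{-1}\ll m\log m .
\end{equation}

\subsection{The points approached by \texorpdfstring{\(P\)}{P}}\label{subsec:approached}

\begin{lemma}\label{lem:half}
There is a power \(m\ge p\) of \(p\), with \(d\le m^{D-a}\ll d\), and a
decomposition \(\pi^*[c]=E+E'\) into disjoint effective divisors over
\(K\), with the following properties. We have \(\deg E\le n/2\), and there
is no place at which \(P\) is close to a point of \(E'\).
\end{lemma}

\begin{proof}
Fix a finite set \(\Sigma\) of places, containing the archimedean ones and
those above \(p\). We require that, outside \(\Sigma\), the pair
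\((\Cbar,\Cbar\setminus C)\) and the morphism \(f\) have good reduction,
and that \(\Omega_v\) is the residue disc of \(c\).

Suppose that \(v\notin\Sigma\) and that \(P\) is \(v\)-adically close to
\(Q\). We claim that \(\pi\) is unramified at \(Q\). Embed \(\Qbar\) in
\(\mathbb C_v\) so that \(\tilde s\) lies above the component of \(Q\). By
Abhyankar's lemma, the tower is a Kummer tower in \(x\) over the strict
henselization of the model at the reduction of \(c\). The component of this
Kummer tower through \(\tilde s\) contains a point above \(Q\). Let
\(I\subset\Gamma\) be its inertia group. Since \(x(s)\) has positive
valuation, the inertia group of \(K(s)\) at the chosen place acts on
\(\tilde s\) through an open subgroup of \(I\). This subgroup lies in
\(H\). Thus the Lie algebra of \(I\) lies in \(\fh\), so \(I\subseteq H\).
This proves the claim.

Let \(0\ne U\in\Lambda\) be the logarithm of the local monodromy at \(c\).
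Choose a surjective linear form \(\lambda:\Lambda\to\mathbb Z_p\) that
vanishes on \(\Lambda\cap\fh\). The number of unramified points above \(c\)
is at most \(n\) times the Haar measure of
\[
 \{g\in\Gamma:\lambda(\Ad(g)U)\in m\mathbb Z_p\}.
\]
Since \(\fg\) is simple, the conjugates of \(U\) span \(\fg\). The regular
function \(g\mapsto\lambda(\Ad(g)U)\) on \(G\) is therefore nonzero, and
the measure decreases to zero as \(m\to\infty\). For each \(m\), the
measure is a continuous function of \(\lambda\), which ranges over a
compact set. By Dini's theorem, it is at most \(\frac14\) for all
\(\lambda\) once \(m\) exceeds a constant.

At the places of \(\Sigma\), the point \(P\) is close to at most
\(d\,\#\Sigma\) closed points above \(c\). For each of them, the degree
times the ramification index is the size of an orbit of the decomposition
group of \(c\) on \(H\Gamma_m\backslash\Gamma\). By \S\ref{subsec:tower},
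this is at most \(m^a\).

Let \(E\) be the part of \(\pi^*[c]\) supported on these closed points and
on the unramified ones. Then \(\deg E\le n/4+d\,m^a\,\#\Sigma\). It remains
to take the least \(m\ge p\) that exceeds the above constant and satisfies
\(m^{D-a}\ge4d\,\#\Sigma\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let \(m\), \(E\) and \(E'\) be as in Lemma~\ref{lem:half}. We restrict the
Green functions of \(\pi^*\overline c\) to the components containing the
points of \(E\), respectively of \(E'\). This gives a decomposition
\(\pi^*\overline c=\overline E+\overline E{}'\). Set
\(\epsilon:=(\deg E)/n\le\frac12\). Then
\(\overline E\cdot\overline E{}'=0\) and
\(\pi_*\overline E=\epsilon n\,\overline c\). Consider
\[
 \overline F:=(1-\epsilon)\overline E-\epsilon\overline E{}' .
\]
We have \(\pi_*\overline F=0\), so \(\deg F=0\) and
\(\overline F\cdot\overline L=0\). By the projection formula and
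\eqref{eq:cusp},
\[
 -\overline F{}^2=-\epsilon(1-\epsilon)\,n\,\overline c{}^2\ll nm\log m .
\]

The functions \(g_{E',v}\) vanish at the points of \(P\), and the measures
\(\omega_{E,v}\) are nonnegative. Hence \eqref{eq:intersection} and
\eqref{eq:cusp} give
\[
 \overline E\cdot\overline P\ge d\bigl(c_1h-O(m\log m)\bigr).
\]
Since \(0\in B\), the discs \(\Delta_z\) avoid \(E'\), so that
\(\overline P\cdot\overline E{}'=\sum_v\sum_z\int g_{E',v}\,\omega_z\). On
the connected set \(\overline\Delta_z\), the function \(g_{E',v}\) vanishes
at \(z\), so it is at most the oscillation of \(\log|x|_v\) on that set.
This oscillation is zero at finite places and at most \(\log3\) at
archimedean ones. Thus \(\overline P\cdot\overline E{}'\ll d\), and
\[
 \overline F\cdot\overline P_0\ge\tfrac12c_1dh-O(dm\log m).
\]

If \(h\) is at most a suitable constant times \(m\log m\), there is nothing
to prove. Otherwise, since \(n\ge d\), Proposition~\ref{prop:point} gives
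\(d^2h^2\ll dh\cdot nm\log m\). Therefore
\[
 h\ll\frac nd\,m\log m\ll m^{a+1}\log m\ll d^{(a+1)/(D-a)}\log(2d).\qedhere
\]
\end{proof}

\section{The two Sen operators}\label{sec:sen}

From now on \(\fg\) is only semisimple. Fix a place \(w\mid p\) of \(K\),
identify \(\mathbb C_w\) with \(\Cp\), and set
\(\widetilde C:=\varprojlim_m C_{m,w}^{\an}\). The group \(\Gamma\) acts on
\(\widetilde C\), and the pullback of \(\mathbb W\) is the constant sheaf
\(\fg\).

\subsection{The Sen plane}\label{subsec:plane}
The local system \(\mathbb W\) is de Rham \cite{Sch13,LZ17} and has
unipotent local monodromy. By \cite[\S\S3.2 and~3.4]{DLLZ23}, it
corresponds to a filtered vector bundle \(M\) on \(\Cbar_{K_w}\) with a
logarithmic connection. On the pro-Kummer \'etale site, there is an
isomorphism
\begin{equation}\label{eq:ht}
 \mathbb W\otimes\OC\cong\bigoplus_i\gr^iM\otimes\OC(-i)
\end{equation}
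compatible with the Higgs fields. Locally \(\OC=\Ohat[Y]\) is a polynomial
ring over the completed structure sheaf. After trivializing the Tate twists
and the logarithmic differentials, the Higgs field is \(\partial_Y\) on the
left and \(\theta+\partial_Y\) on the right. Here
\(\theta:\gr^iM\to\gr^{i-1}M\) is the Kodaira--Spencer map.

Let \(z\in\widetilde C\) lie above a point of \(C(\overline{K_w})\). By
functoriality, \eqref{eq:ht} specializes at \(z\), for some value of \(Y\)
in \(\Cp\), to the Hodge--Tate decomposition of the fiber. Let \(\mu\) be
multiplication by \(i\) on \(\gr^iM\). Its specialization \(\Theta_z\) is,
up to sign, the Sen operator of the fiber. By Sen's theorem \cite{Sen73},
\(\Theta_z\) lies in the \(\Cp\)-span of the Lie algebra of the image of
the local Galois group.

Suppose first that \(\theta\ne0\). Let \(\mathcal N\subset\End(\gr M)\) be
the saturated line subbundle containing \(\theta\), and let \(\theta_0\) be
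a local generator of \(\mathcal N\). Since \([\theta,\mu]=\theta\), the
operator \(\ad\theta+\partial_Y\) kills \(\mu-Y\theta\) and \(\theta_0\).
These are therefore sections of \(\End\mathbb W\otimes\Ohat\). They are
linearly independent at every point. Their exterior product is
\(\mu\wedge\theta_0\), which does not depend on the choice of \(Y\). On
\(\widetilde C\) it defines a nowhere vanishing global section
\[
 \xi\quad\text{of}\quad
 {\textstyle\bigwedge^2}\End(\fg)\otimes\mathcal N^{-1}\otimes\Ohat .
\]
We write \(\fb_\xi\) for the plane with Pl\"ucker vector \(\xi\). If
\(\theta=0\), we take instead \(\xi:=\mu\) and \(\mathcal N:=\mathcal O\),
and we let \(\fb_\xi\) be the line through \(\xi\). In both cases,
\begin{equation}\label{eq:plane}
 \xi(gz)=g\,\xi(z)\quad(g\in\Gamma),\qquad \Theta_z\in\fb_{\xi(z)} .
\end{equation}

\subsection{Functions of the plane}\label{subsec:functions}
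Let \(|\xi|\) be the maximum of the absolute values of the coordinates of
\(\xi\) in a basis of a \(\Gamma\)-stable lattice.

\begin{lemma}\label{lem:mass}
Let \(f_1,\ldots,f_k\) be forms of degree \(e\) over \(\Cp\), and let
\(\eta\in|\Cp^\times|\). Then
\[
 u:=\log\max\bigl(\eta,\ |f_1(\xi)|/|\xi|^e,\ldots,|f_k(\xi)|/|\xi|^e\bigr)
\]
is the pullback of a piecewise linear function on some \(C_{m',w}^{\an}\),
and \(\|u\|\le2e\deg\mathcal N^{-1}\).
\end{lemma}

The bound does not depend on \(\eta\) or on the coefficients of the
\(f_i\).

\begin{proof}
By the ultrametric inequality, the two expressions \(|\xi|^e\) and
\(\max(\eta|\xi|^e,\max_i|f_i(\xi)|)\) do not change when \(\xi\) is moved
by a sufficiently small multiple of \(|\xi|\). In particular they are
invariant under some \(\Gamma_{m'}\). They therefore define two metrics on
the pullback of \(\mathcal N^{-e}\) to \(C_{m',w}^{\an}\).

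Over an affinoid neighborhood of any point of \(\Cbar_w^{\an}\), a section
of \(\Ohat\) on the tower is a uniform limit of analytic functions on
finite covers of that affinoid. In both expressions we may thus replace
\(\xi\) by a vector of analytic functions on such a cover. The logarithm of
a maximum of absolute values of analytic functions without common zero is
piecewise linear and subharmonic, and both properties descend along finite
covers. So the two metrics are piecewise linear with nonnegative curvature.
Each curvature has normalized mass \(e\deg\mathcal N^{-1}\), and \(dd^cu\)
is their difference.
\end{proof}

\subsection{The conditions at a special point}\label{subsec:conditions}
Let \((s,\fh)\) be a special pair with \(\kappa\ge3\), and set
\[
 q:=N-\kappa+1<N .
\]
Let \(\fh^\circ\subset\fh\otimes\Cp\) be the set of \(\Theta\) such that
\(\ad\Theta\) has rank at least \(\kappa\) on \((\fg/\fh)\otimes\Cp\). For
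a plane or line \(\fb_\xi\) defined over \(\Cp\), consider the
constructible set
\[
 V_\xi:=\{g\in G(\Cp):\fb_\xi\text{ meets }\Ad(g)\fh^\circ\}.
\]

\begin{lemma}\label{lem:dimension}
We have \(\dim V_\xi\le q\).
\end{lemma}

\begin{proof}
Fix a nonzero \(\Theta'\in\fb_\xi\cap(\fg\otimes\Cp)\), and consider the
map \(g\mapsto\Ad(g)^{-1}\Theta'\bmod\fh\). At a point \(g\) with
\(\Theta:=\Ad(g)^{-1}\Theta'\in\fh^\circ\), its differential is
\(y\mapsto[\Theta,y]\bmod\fh\), which has rank at least \(\kappa\). These
points therefore form a set of dimension at most \(N-\kappa\). This set
depends only on the line through \(\Theta'\), which moves in a family of
dimension at most one.
\end{proof}

Let \(\mathcal Z\subset\widetilde C\) be the preimage of the \(d\) points
of \(P\) in \(X_w^{\an}\). It is a union of \(d\) orbits of the compact
group \(H\Gamma_m\).

\begin{lemma}\label{lem:meets}
If \(g\in\Gamma\) and \(z\in g\mathcal Z\), then \(V_{\xi(z)}\) meets
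\(g\Gamma_m\).
\end{lemma}

\begin{proof}
Write \(z=g'z_0\), where \(g'\in g\Gamma_m\) and \(z_0\) is the image of a
point of \(H\tilde s\) under a \(K\)-embedding \(\Qbar\to\Cp\). The local
Galois group acts on \(z_0\) through \(H\). Sen's theorem and the
definition of \(\kappa\) give \(\Theta_{z_0}\in\fh^\circ\). By
\eqref{eq:plane}, \(g'\in V_{\xi(z)}\).
\end{proof}

\section{The capacity estimate}\label{sec:capacity}

We now construct a function of small energy that equals one on \(P\). The
idea is to treat the \(m^N\) translates \(g\mathcal Z\) simultaneously,
using only \(O(m^{q+1})\) functions of bounded energy.

\subsection{Slicing}\label{subsec:slicing}
Let \(S\subset\{1,\ldots,N\}\) and \(i\notin S\). Let \(F(\xi,t_S,t_i)\) be
a polynomial, homogeneous of degree \(e\) in \(\xi\), and let
\(b=(b_S,b_i)\in(\mathbb Z/m)^{S\cup\{i\}}\). We write \(|F|_b\) for the
Gauss norm of \(F(\xi,\cdot)\) on the closed polydisc with center \(b\) and
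radii \(1/m\), divided by \(|\xi|^e\). We define \(|F|_b^+\) in the same
way, with the radius in \(t_i\) enlarged to \(p/m\).

These are the Gauss norms, on two concentric discs, of the polynomial in
one variable \(F(\xi,\beta,t_i)\), where \(\beta\) is the Gauss point of
the polydisc in the variables \(t_S\). Its Newton polygon gives the
following two facts.
\begin{enumerate}
\item[(a)] If this polynomial is nonzero and has a root with
 \(|t_i-b_i|\le1/m\), then \(|F|_b^+\ge p|F|_b>0\).
\item[(b)] If \(|F|_b^+>|F|_b\), it is nonzero and has a root with
 \(|t_i-b_i|<p/m\). For given \(\xi\) and \(b_S\), this happens for at most
 \(\deg F\) classes \(b_i\).
\end{enumerate}
For \(g\in\Gamma\), we abbreviate the index \((t_S(g),t_i(g))\bmod m\) to
\(g\).

\begin{lemma}\label{lem:equations}
For \(\#S\le q\) and \(i\notin S\), there are finite sets
\(\mathcal F_{S,i}\) of such polynomials, of bounded cardinality and
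degree, with the following property. If \(V_\xi\) meets \(g\Gamma_m\), then
there are a set \(S\) with \(\#S\le q\) and polynomials
\(F_i\in\mathcal F_{S,i}\) such that, at \(\xi\),
\begin{equation}\label{eq:roots}
 |F_i|_g^+\ge p\,|F_i|_g>0\qquad\text{for all }i\notin S .
\end{equation}
\end{lemma}

\begin{proof}
Let \(Z_\xi\subset\mathbb A^N\) be the Zariski closure of \(t(V_\xi)\). For
every \(S\) and \(i\notin S\), some nonzero polynomial in \((t_S,t_i)\)
vanishes on all components of \(Z_\xi\) of dimension \(\#S\). The sets
\(V_\xi\) form a constructible family over a product of Grassmannians, with
parameters \((\fb_\xi,\fh)\). At the generic point of an irreducible
subvariety of parameters, we can choose such a polynomial, clear its
denominators, and specialize it over a dense open subset. By noetherian
induction, we obtain a finite list of polynomials, homogeneous in the
Pl\"ucker coordinates, one of which is suitable for each value of the
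parameters. Substituting the given \(\fh\) defines \(\mathcal F_{S,i}\).
The bounds are uniform, since \(D\) and \(\kappa\) take finitely many
values.

Suppose that \(V_\xi\) meets \(g\Gamma_m\). Then a component \(Z\) of
\(Z_\xi\) meets the closed polydisc with center \(t(g)\) and radii \(1/m\).
By Lemma~\ref{lem:dimension}, \(k:=\dim Z\le q\). The intersection is an
affinoid of dimension \(k\). Its reduction has dimension \(k\) and is
finite over the reduction of the polydisc. It therefore has a Berkovich
point \(y\) at which \(k\) of the functions \((t_j-t_j(g))/m\) have
algebraically independent residues. Let \(S\) be the set of their indices,
so that \(t_S(y)\) is the Gauss point \(\beta\). For \(i\notin S\), choose
\(F_i\in\mathcal F_{S,i}\) such that \(F_i(\xi,\cdot)\) is nonzero and
vanishes on \(Z\). Then \(t_i(y)\) is a root of \(F_i(\xi,\beta,\cdot)\),
and (a) applies.
\end{proof}

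\subsection{Averaging over translates}\label{subsec:averaging}
Let \(\sigma\) be the probability measure proportional to \(\omega_{L,w}\).
It is the normalized pullback of a measure on \(\mathbb P^1\), so it lifts
to a \(\Gamma\)-invariant probability measure on \(\widetilde C\).

\begin{proposition}\label{prop:capacity}
There is a piecewise linear function \(\phi\) on \(X_w^{\an}\), invariant
under \(\Gal(\overline{K_w}/K_w)\) and equal to one at the points of \(P\),
such that
\[
 \mathcal E(\phi)\ll m^{2-\kappa},\qquad
 0\le\int\phi\,d\sigma\ll m^{1-\kappa}.
\]
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:meets} and~\ref{lem:equations}, at every point of
\(g\mathcal Z\) some tuple \((S,(F_i))\) satisfies \eqref{eq:roots}. The
values of \(\xi\) on \(g\mathcal Z\) form a compact subset of a projective
space over \(\Cp\). A nonzero Gauss norm is locally constant in \(\xi\).
Hence there is \(\eta\in|\Cp^\times|\) such that, for all
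\(g\in\Gamma/\Gamma_m\) and all points of \(g\mathcal Z\), the tuple can be
chosen with \(|F_i|_g\ge\eta\). The number \(\eta\) may depend on \(s\) and
\(m\).

For \(F\in\mathcal F_{S,i}\) and \(b\in(\mathbb Z/m)^{S\cup\{i\}}\), define
a function on \(\widetilde C\) by
\[
 \psi_{F,b}:=\min\Bigl(1,\
 \log_p\max(\eta,|F|_b^+)-\log_p\max(\eta,|F|_b)\Bigr),
\]
where \(\log_p\) is the real logarithm to base \(p\). It takes values in
\([0,1]\). A Gauss norm is a maximum of absolute values of Taylor
coefficients, suitably scaled, and these are forms of degree \(e\) in
\(\xi\). By Lemma~\ref{lem:mass} and \eqref{eq:pl}, the function
\(\psi_{F,b}\) is piecewise linear at some finite level, and
\(\mathcal E(\psi_{F,b})\ll1\). There are \(O(m^{q+1})\) of these
functions. We regard them all on one curve \(C_{m',w}^{\an}\), with
\(m\mid m'\).

For \(g\in\Gamma/\Gamma_m\), set
\[
 \phi_g:=\max_{(S,(F_i))}\ \min_{i\notin S}\psi_{F_i,g}.
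\]
By the choice of \(\eta\), we have \(\phi_g=1\) on \(g\mathcal Z\).

Fix a point of \(C_{m',w}^{\an}\), a tuple \((S,(F_i))\) and a class
\(b_S\). By (b), only boundedly many \(g\in\Gamma/\Gamma_m\) satisfy both
\(t_S(g)\equiv b_S\) and \(\min_i\psi_{F_i,g}>0\) at that point. As the
number of tuples is bounded, this gives
\begin{equation}\label{eq:sum}
 \sum_g\phi_g\ll m^q .
\end{equation}

Now subdivide a finite graph carrying all the \(\psi_{F,b}\), so that on
each open edge they are affine and their order is constant. Suppose that
\(\phi_g\) has nonzero slope on an edge. Then it is positive there, it
equals \(\min_i\psi_{F_i,g}\) for some tuple, and so it equals one of the
functions \(\psi_{F_i,g}\). By the preceding paragraph, a given
\(\psi_{F,b}\) arises in this way for boundedly many \(g\). Hence, on every
edge,
\[
 \sum_g|\nabla\phi_g|^2\ll\sum_{F,b}|\nabla\psi_{F,b}|^2 .
\]
Integrating, we obtain
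\begin{equation}\label{eq:energy}
 \sum_g\mathcal E(\phi_g)\ll m^{q+1}.
\end{equation}

There are \(m^N\) classes \(g\), and \(q-N=1-\kappa\). By \eqref{eq:sum}
and \eqref{eq:energy}, one of them satisfies
\[
 \mathcal E(\phi_g)+m\int\phi_g\,d\sigma\ll m^{2-\kappa}.
\]
The function \(z\mapsto\phi_g(gz)\) satisfies the same bound and equals one
on \(\mathcal Z\). We average it over \(H\Gamma_m\), which gives a function
on \(X_w^{\an}\). This function is defined over a finite extension of
\(K_w\), and we average it over its Galois conjugates. Both operations
preserve the integral and the values at the points of \(P\), and neither
increases the energy.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Since \(h\ge1\), we may assume that \(d\) is large. Let \(m\) be the
largest power of \(p\) with \(m^D\le d\), so that \(n\le d\ll n\). Let
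\(\phi\) be the function of Proposition~\ref{prop:capacity}. Let
\(\overline F\) be the zero divisor with Green function \(\phi\) at \(w\)
and zero at the other places. Up to the weight of \(w\), we have
\[
 \overline F\cdot\overline P_0=d\Bigl(1-\int\phi\,d\sigma\Bigr)\ge\frac d2,
 \qquad
 -\overline F{}^2=n\,\mathcal E(\phi)\ll d\,m^{2-\kappa}.
\]
Proposition~\ref{prop:point} gives \(d^2\ll d^2(h+\log d)\,m^{2-\kappa}\).
Hence
\[
 h+\log d\gg m^{\kappa-2}\gg d^{(\kappa-2)/D}.
\]
Since \(\kappa\ge3\), the term \(\log d\) is negligible for large \(d\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Under \eqref{eq:criterion} we have \(\kappa\ge3\) and
\((\kappa-2)/D>(a+1)/(D-a)\). There are finitely many possible pairs
\((D,\kappa)\). Theorems~\ref{thm:lower} and~\ref{thm:upper} therefore
bound \(d(s)\), and Theorem~\ref{thm:upper} then bounds \(h(s)\).
Northcott's theorem gives finiteness.

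If \(\kappa\ge2a+4\), then \(\kappa-2\ge2(a+1)\). Moreover \(D-a>D/2\),
because \(D\ge\kappa\). So \eqref{eq:criterion} holds.
\end{proof}

Condition \eqref{eq:criterion} can be written
\((1-a/D)(\kappa-2)>a+1\). It therefore suffices to check it for an upper
bound on \(a\) and lower bounds on \(D\) and \(\kappa\).

\begin{proof}[Proof of Corollary~\ref{cor:mum}]
The logarithm \(U\) of the local monodromy is a regular nilpotent element
of \(\fg\). The decomposition group preserves the line through \(U\), so
\(a\le r+1\). The graded pieces of the limit mixed Hodge structure
\cite{Sch73} have dimension at most one, so the Hodge numbers of
\(\mathbb V\) are at most one. Each Sen operator is therefore regular
semisimple in \(\fg\), and it lies in \(\fh\). The weight zero thus occurs
in \(\fg/\fh\) with multiplicity at most \(r-1\), so
\(\kappa-2\ge D-r-1\). Hence \eqref{eq:criterion} holds whenever
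\begin{equation}\label{eq:mum}
 D>r+1\qquad\text{and}\qquad (D-r-1)^2>(r+2)D .
\end{equation}
This condition is preserved when \(D\) increases. For \(D=4r\) it reads
\(5r^2-14r+1>0\), which holds for \(r\ge3\). This proves (1).

A proper reductive algebraic subalgebra of \(\mathfrak{sp}_{2r}\) has
codimension \(D\ge4r-4\) \cite{Man66}. For \(D=4r-4\), condition
\eqref{eq:mum} reads \(5r^2-34r+33>0\), which holds for \(r\ge6\). For
\(r=5\), it holds when \(D\ge17\). If \(r=5\) and \(D=16\), then \(\fh\)
has dimension \(39\), hence rank at least three. So \(\kappa\ge14\), and
\eqref{eq:criterion} follows from \(10\cdot12>7\cdot16\). This proves the
first assertion of (2).

An algebraic class is fixed, after a Tate twist, by an open subgroup of the
Galois group. Its stabilizer in \(\Sp_{2r}\) is reductive, because in the
Betti realization it is stable under the Cartan involution given by the
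Weil operator. Outside the finite set, this stabilizer is therefore
\(\Sp_{2r}\). Similarly, if \(\mathbb V_s\) is semisimple, then the Zariski
closure of the Galois image is reductive, so it contains \(\Sp_{2r}\). The
similitude character has infinite order, so the image is open in
\(\GSp_{2r}(\mathbb Q_p)\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mt}]
Set \(u:=g(g+1)\). An open subgroup of the decomposition group at the given
point preserves a Lagrangian subspace of the Tate module. It acts by the
cyclotomic character on this subspace and trivially on the quotient. Hence
\(a\le u/2+1\).

Suppose that \(\End_{\Qbar}(A_s)=\mathbb Z\) and that the Galois image is
not open. By Pink's theorem quoted in the introduction, \(g\ge10\). By
Faltings' theorems \cite{Fal83}, the algebraic hull \(\fh\) of \(\fh_s\) is
a proper semisimple subalgebra of \(\mathfrak{sp}_{2g}\) that acts
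absolutely irreducibly. We extend scalars to \(\Cp\). A Sen operator
\(\Theta\) has two eigenvalues on \(\mathbb V_s\), so modulo scalars it
lies in a single simple factor \(\fh_1\) of \(\fh\). Let \(\nu\) be the
rank of \(\ad\Theta\) on \(\fh\). We claim that
\begin{equation}\label{eq:small}
 \dim\fh\le3+\tfrac12g(g-1),\qquad \nu\le\tfrac14g(g-2).
\end{equation}

Suppose first that \(\fh\) is not simple. Then
\(\mathbb V_s=V_1\otimes V_2\), with \(\fh_1\) acting on \(V_1\) and the
other factors on \(V_2\). One of the two spaces is symplectic, of dimension
\(k\ge2\), and the other is orthogonal, of dimension \(2g/k\ge3\). So
\(\dim\fh\le\binom{k+1}2+\binom{2g/k}2\), and this is largest for \(k=2\).
If \(V_1\) is orthogonal, then \(\dim V_1\le g\) and
\(\nu\le\frac g2(\frac g2-1)\). If \(V_1\) is symplectic, then
\(\dim V_1\le2g/3\) and \(\nu\le\frac g3(\frac g3+1)\). This gives
\eqref{eq:small}.

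Suppose next that \(\fh\) is simple. If \(\dim\fh\le2g\), then
\eqref{eq:small} is clear. Otherwise, by the classification of irreducible
representations of dimension less than \(\dim\fh\) \cite{AVE67}, the pair
\((\fh,2g)\) is one of
\[
 (\mathfrak{sl}_6,20),\quad(\mathfrak{so}_{11},32),\quad
 (\mathfrak{so}_{12},32),\quad(\mathfrak e_7,56),\quad
 (\mathfrak{so}_{13},64).
\]
Since \(\ad\Theta\) has eigenvalues \(0,\pm1\), we have \(\nu\le18\) for
\(\mathfrak{sl}_6\) and \(\nu\le30\) for \(\mathfrak{so}_{12}\). In the
other cases the bound \(\nu\le\dim\fh\) suffices. This proves the claim.

The rank of \(\ad\Theta\) on \(\mathfrak{sp}_{2g}\) is \(u\). So
\eqref{eq:small} gives \(D\ge\frac32u-3\) and \(\kappa\ge\frac34(u+g)\).
For these values and \(a=u/2+1\),
\[
 (D-a)(\kappa-2)-(a+1)D=\tfrac34gu-\tfrac{13}2u-3g+14,
\]
which is positive for \(g\ge10\). We conclude by Theorem~\ref{thm:main}.
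\end{proof}

\begin{remark}\label{rem:nl}
For divisor classes, Theorem~\ref{thm:main} is a statement about the Hodge
locus itself. Let \(f\) be a family of surfaces, and let
\(\mathbb V\subset R^2f_*\mathbb Q_p\) be the orthogonal complement of the
N\'eron--Severi group of the geometric generic fiber. Suppose that
\(\mathbb V\) has rank at least five and full orthogonal monodromy. If
\(\fh\) is the stabilizer of a nonzero divisor class
\(\alpha\in\mathbb V_s(1)\), then \(\fg/\fh\cong\alpha^\perp\), so
\(\kappa/2\) is the geometric genus \(p_g\). The Picard number jumps only
at algebraic points. Thus, if some cusp satisfies \(a\le p_g-2\), the
Noether--Lefschetz locus in \(C(\mathbb C)\) is finite.
\end{remark}

\end{document}
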